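\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=28mm,vmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\NN{\mathbb N}
\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\HH{\mathcal H}
\def\girth{\mathrm{girth}}

\begin{document}

\title{Property A for sparse sets and successors of $E_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a countable Borel equivalence relation which is an immediate successor of $E_0$ under Borel reducibility. This solves the problem of finding a minimal cover of a non-smooth countable Borel equivalence relation, and it provides the measure successors whose existence was left open by Conley and Miller. The relation comes from a free profinite action of the free group of rank two, and its restriction to a Borel set is hyperfinite exactly when the set is null. The main step is to prove that subsets of vanishing density in a suitable tower of finite graphs have Property~A. We obtain continuum many incomparable successors, and an initial segment of the non-smooth Borel equivalence relations isomorphic to $(\NN\cup\{\infty\})^{\NN}$.
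\end{abstract}

\maketitle

\section{Introduction}

Borel reducibility compares classification problems by their difficulty. The bottom of the resulting hierarchy is described by the dichotomy of Harrington, Kechris and Louveau \cite{HKL}: a Borel equivalence relation is either smooth or lies above the relation $E_0$ of eventual equality of binary sequences. Beyond $E_0$ the order is very complicated. Adams and Kechris \cite{AK} found continuum many incomparable relations with countable classes, and Hjorth \cite{Hj12} found such a family among the treeable relations. These results leave open whether there is a next step after $E_0$.

In this paper, we construct such a step by means of coarse geometry. Our starting point is an idea of Fu, Li and Zhang \cite{FLZ}, who characterised Yu's Property~A \cite{Yu} by the equality of the maximal and reduced Roe algebras. They show that a space without Property~A carries finite graphs with edges of bounded length, large girth and large mean degree $b$. They then compare two norms of a signed adjacency operator, one of order $b$ and the other of order $\sqrt b$. We make a comparison of this kind at all levels of a tower of finite graphs at once. It shows that sparse subsets of the tower have Property~A, and this in turn controls every null set in the inverse limit.

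Let us fix some terminology. For Borel equivalence relations $E,F$ on standard Borel spaces, $E\le_BF$ means that there is a Borel map $\varphi$ with $x\,E\,y\Leftrightarrow\varphi(x)\,F\,\varphi(y)$. The associated equivalence and strict order are written $\sim_B$ and $<_B$, and $\oplus$ denotes disjoint union. A relation is \emph{smooth} if it reduces to equality on $\mathbb R$, \emph{countable} if its classes are countable, and \emph{hyperfinite} if it is the union of an increasing sequence of Borel equivalence relations with finite classes. Throughout, $\Gamma$ is the free group on $s_1,s_2$. We put $S:=\{s_1^{\pm1},s_2^{\pm1}\}$ and write $B_R$ for the ball of radius $R$ in $\Gamma$. The orbit equivalence relation of a $\Gamma$-space $X$ is denoted by $E_X$.

\subsection{Successors of $E_0$}

We call $E$ an \emph{immediate successor}, or \emph{minimal cover}, of $F$ if $F<_BE$ and no Borel equivalence relation lies strictly between them. The problem of finding a non-smooth countable Borel equivalence relation with a minimal cover is recorded by Schneider and Thomas \cite{ST}. Its basic case asks whether there is a minimal non-hyperfinite countable relation.

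The closest earlier work concerns the weaker notion of \emph{measure reducibility}. Here one asks, for each Borel probability measure on the domain, for a Borel reduction defined on a conull Borel set. Conley and Miller \cite{CM} proved that the countable relations strictly above $E_0$ in this order have no countable basis. They analysed the successors of $E_0$ in this order, called \emph{measure successors}, but left their existence open. The Borel problem has a further difficulty, since no null set may be discarded.

Our main result is the following.

\begin{introthm}\label{thm:successor}
There is a free continuous action of $\Gamma$ on a Cantor space $X$ such that $E_0<_BE_X$, and every Borel equivalence relation $F\le_BE_X$ satisfies
\[
F\le_BE_0\quad\text{or}\quad F\sim_BE_X.
\]
Moreover, there are continuum many such actions whose orbit equivalence relations are pairwise $\le_B$-incomparable.
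\end{introthm}

These relations are treeable, since the actions are free. Any two incomparable ones have greatest lower bound $E_0$. The theorem also settles the measure-theoretic question, and it supplies minimal covers for other relations.

\begin{introcor}\label{cor:covers}
Let $X$ be as in Theorem~\ref{thm:successor}. Then:
\begin{enumerate}
\item $E_X$ is a measure successor of $E_0$.
\item If $F$ is a non-smooth countable Borel equivalence relation and $E_X\not\le_BF$, then $F\oplus E_X$ is an immediate successor of $F$.
\end{enumerate}
\end{introcor}

Taking disjoint unions, we can describe a whole initial segment of the hierarchy.

\begin{introcor}\label{cor:segment}
The $\sim_B$-classes of non-smooth Borel equivalence relations have a downward closed subset which is order isomorphic to $(\NN\cup\{\infty\})^{\NN}$ with the coordinatewise order.
\end{introcor}

\subsection{Null sets and Property A}

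Our spaces are inverse limits $X=\varprojlim X_m$ of finite transitive $\Gamma$-sets. The uniform measures on the $X_m$ define an invariant probability measure $\mu$ on $X$. We use towers which we call \emph{admissible} (Definition~\ref{defn:admissible}); they are obtained by taking successive random lifts of very large degree. The dichotomy in Theorem~\ref{thm:successor} comes from the next result.

\begin{introthm}\label{thm:null}
Let $X$ be the inverse limit of an admissible tower and $Z\subseteq X$ be a Borel set. Then $E_X|Z$ is hyperfinite \emph{if and only if} $\mu(Z)=0$.
\end{introthm}

This rests on a statement about finite graphs.

\begin{introthm}\label{thm:propertyA}
Let $(X_m)$ be an admissible tower, and let $A_j\subseteq X_{M_j}$ be non-empty sets with $|A_j|/|X_{M_j}|\to0$. Give $A_j$ the metric induced from the Schreier graph of $X_{M_j}$. Then the coarse disjoint union $\bigsqcup_jA_j$ has Property~A.
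\end{introthm}

The idea of approaching successors of $E_0$ through small sets is not new. In work announced in seminar talks, Greb\'ik and Lutz proposed a measurable form of lossless expansion as a sufficient condition for being a measure successor. For Bernoulli shifts, sets of small measure were studied by Cs\'oka, Harangi and Vir\'ag \cite{CHV} and by Fr\k{a}czyk \cite{Fra}, who proved that they are approximately hyperfinite when the group is exact. However, the analogue of Theorem~\ref{thm:null} fails for the shift on $\{0,1\}^\Gamma$, which has mutually singular, essentially free invariant measures. Our passage from uniform amenability to Borel hyperfiniteness follows Naryshkin and Vaccaro \cite{NV}, and we include a proof of the version we need.

\subsection{Outline of proofs}

Section~\ref{sec:prep} recalls the large-girth criterion of \cite{FLZ} and bounds the density of large-girth graphs drawn on an almost forest. Section~\ref{sec:lifts} constructs admissible towers, using the strong convergence theorem of Bordenave and Collins \cite{BC} and a first moment count.

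Theorem~\ref{thm:propertyA} is proved in Section~\ref{sec:sparse}. The difficulty is that the tower is controlled only one step at a time, whereas a set may become sparse over arbitrarily many steps. Where this happens gradually, the square roots of its conditional distributions form an almost equivariant family of vectors, and the norm comparison applies. Where it happens abruptly, the set lies over an almost forest. Both estimates lose constant factors. This is harmless because the criterion of \cite{FLZ} lets us choose the mean degree as large as we like.

In Section~\ref{sec:null}, we cover a null set by clopen sets of rapidly decreasing measure and glue the data given by Property~A. This proves Theorem~\ref{thm:null}. Theorem~\ref{thm:successor} and its corollaries are deduced in Section~\ref{sec:succ}.

\subsection*{AI use statement}
This paper, including its proofs, was written by the AI model Claude.

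\section{Preparations: lifts and large-girth graphs}\label{sec:prep}

\subsection{Lifts and kernels}

The \emph{Schreier graph} of a $\Gamma$-set $Z$ has an edge joining $z$ to $s_iz$ for each $(z,i)\in Z\times\{1,2\}$; loops and multiple edges are allowed. Its path metric $d$ takes the value $\infty$ between different orbits. For a finite set $U\subseteq Z$, let $e(U)$ be the number of edges with both ends in $U$. Let $\girth(Z)$ be the least length of a non-trivial element of $\Gamma$ having a fixed point in $Z$. The group acts on $\ell^2(Z)$ by $(\gamma f)(z)=f(\gamma^{-1}z)$.

Let $Y$ be a non-empty finite $\Gamma$-set. A \emph{lift of degree $N$} is an equivariant map $Y'\to Y$ all of whose fibres have $N$ points. We write $\HH(Y'/Y)\subseteq\ell^2(Y')$ for the $\Gamma$-invariant subspace of functions with sum zero on every fibre.

A \emph{kernel on $Y$ of propagation at most $R$} is a function $t:\Gamma\times Y\to\CC$ supported in $B_R\times Y$. Given an equivariant map $Z\to Y$, $z\mapsto\bar z$, it defines a bounded operator $t^Z$ on $\ell^2(Z)$ by
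\[
\langle t^Zf,f'\rangle=\sum_{z\in Z}\sum_{\gamma\in\Gamma}t(\gamma,\bar z)f(z)\overline{f'(\gamma z)}.
\]
Every free orbit over $Y$ is isomorphic to $\Gamma$ with the map $\gamma\mapsto\gamma y$ for some $y\in Y$. Hence $\|t^Z\|$ is the same for all free $\Gamma$-sets $Z$ mapping onto $Y$, for example $Z=\Gamma\times Y$ with the diagonal action. We denote this norm by $\|t\|_r$. For a lift $Y'\to Y$, the operator $t^{Y'}$ preserves $\HH(Y'/Y)$, and we denote the norm of its restriction by $\|t\|_{Y'/Y}$.

\subsection{Large-girth graphs}

A discrete metric space has \emph{bounded geometry} if its balls of any given radius have uniformly bounded cardinality. Such a space has \emph{Property~A} if, for all $r,\varepsilon>0$, one can find $\rho>0$ and probability measures $\xi_x$ supported within distance $\rho$ of $x$, such that $d(x,y)\le r$ implies $\|\xi_x-\xi_y\|_1<\varepsilon$. The \emph{coarse disjoint union} of finite metric spaces $A_1,A_2,\dots$ is obtained by placing points of $A_i$ and $A_j$, for $i\ne j$, at distance $i+j+\operatorname{diam}A_i+\operatorname{diam}A_j$.

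We use the following criterion. The \emph{mean degree} of a finite graph is twice the number of edges divided by the number of vertices.

\begin{thm}[{\cite[Proposition~5.1]{FLZ}}]\label{thm:FLZ}
Suppose that a discrete metric space of bounded geometry fails Property~A, and let $b\ge2$ be an integer. Then there are $R>0$ and simple graphs $G_n$, whose vertex sets are pairwise disjoint non-empty finite subsets of the space, with the following properties. Each $G_n$ has maximum degree at most $2b$ and mean degree greater than $b-2$, adjacent vertices are at distance at most $R$, and $\girth(G_n)\to\infty$.
\end{thm}

By an \emph{$R$-graph} in a $\Gamma$-set $Z$ we mean a simple graph on a subset of $Z$ whose adjacent vertices are at distance at most $R$. For an integer $R\ge1$, put
\begin{equation}\label{eq:kappa}
\kappa:=|B_R|\quad\text{and}\quad k:=3\kappa^3.
\end{equation}

\begin{lem}\label{lem:forest}
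Let $V$ be a finite subset of a $\Gamma$-set such that $e(U)\le(1+1/k)|U|$ for all $U\subseteq B_RV$. Then every $R$-graph $G$ on $V$ with $\girth(G)>4k$ has at most $2|V|$ edges.
\end{lem}

\begin{proof}
Let $H$ be the subgraph of the Schreier graph induced on $B_RV$. Consider a component of $H$ with $n>k$ vertices. Deleting at most $n/k+1\le2n/k$ edges leaves a spanning tree, in which we choose a root. As long as this tree has more than $4k$ vertices, take a vertex farthest from the root among those whose subtree has at least $k$ vertices. That subtree has at most $4(k-1)+1$ vertices, and we cut it off. There are at most $n/k$ such cuts. Thus, after deleting at most $3\kappa|V|/k$ edges of $H$ in total, all components have at most $4k$ vertices.

Represent each edge of $G$ by a path in $H$ of length at most $R$. An edge of $H$ lies on at most $\kappa^2$ of these paths. So at most $3\kappa^3|V|/k=|V|$ of the paths contain a deleted edge. The other edges of $G$ form a graph whose components have at most $4k$ vertices. By the girth assumption this graph is a forest, so it has at most $|V|$ edges.
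\end{proof}

\begin{cor}\label{cor:regular}
Let $G$ be an $R$-graph in a free $\Gamma$-set, with maximum degree at most $\Delta$ and $\girth(G)>4k$. Then its adjacency operator has norm at most $4\sqrt\Delta$.
\end{cor}

\begin{proof}
We may assume that $G$ is finite. The Schreier graph is a forest, so by Lemma~\ref{lem:forest} every non-empty subgraph of $G$ has a vertex of degree at most $4$. Removing such vertices one at a time, we orient $G$ with out-degrees at most $4$. The adjacency operator is $T+T^*$, where $T$ is the matrix of this orientation, and $\|T\|\le\sqrt{4\Delta}$ by the Schur test.
\end{proof}

\section{Random lifts and admissible towers}\label{sec:lifts}

The following proposition provides one step of the tower. Its last condition is used for transitivity and for distinguishing different towers.

\begin{prop}\label{prop:lift}
Let $Y,W$ be non-empty finite $\Gamma$-sets and $m\ge0$ be an integer. There is a lift $Y'\to Y$ of some degree $N\ge2$ such that:
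\begin{enumerate}
\item[(L1)] $\girth(Y')>\girth(Y)$;
\item[(L2)] $\|t\|_{Y'/Y}\le2\|t\|_r$ for every kernel $t$ on $Y$ of propagation at most $m$;
\item[(L3)] for each integer $1\le k\le m$, every $U\subseteq Y'$ with at most $100^{-k}N$ points in each fibre satisfies $e(U)\le(1+1/k)|U|$;
\item[(L4)] $\sum_{s\in S}s\otimes s$ has norm at most $7/2$ on $\HH(Y'/Y)\otimes\ell^2(W)$.
\end{enumerate}
\end{prop}

We take $Y':=Y\times\{1,\dots,N\}$ with $s_i(y,a):=(s_iy,\sigma_{y,i}(a))$, where the $\sigma_{y,i}$ are independent uniform permutations, and let $N\to\infty$. The norm estimates come from the next theorem.

\begin{thm}[{\cite[Theorem~3]{BC}}]\label{thm:BC}
Let $\Gamma'$ be a free group of finite rank, with regular representation $\lambda$. Send its free generators to independent uniform permutations of $N$ points, and let $\pi_N$ be the resulting representation on the vectors of sum zero in $\CC^N$. Then for every $P\in M_n(\CC)\otimes\CC[\Gamma']$,
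\[
\|(\mathrm{id}\otimes\pi_N)(P)\|\longrightarrow\|(\mathrm{id}\otimes\lambda)(P)\|\quad\text{in probability.}
\]
\end{thm}

The version with matrix coefficients is equivalent to the scalar one, because injective $*$-homomorphisms are completely isometric.

\begin{lem}\label{lem:norms}
Conditions \textup{(L2)} and \textup{(L4)} hold with probability tending to one.
\end{lem}

\begin{proof}
Let $\Gamma'$ be free on symbols $z_{y,i}$, and let $\Gamma$ act on $Z:=Y\times\Gamma'$ by $s_i(y,h):=(s_iy,z_{y,i}h)$. A reduced word in $\Gamma$ produces a reduced word in $\Gamma'$, so this action is free. For a kernel $t$, the operators $t^{Y'}|_{\HH(Y'/Y)}$ and $t^Z$ are the images of one element of $M_{|Y|}(\CC)\otimes\CC[\Gamma']$ under $\pi_N$ and $\lambda$. Hence $\|t\|_{Y'/Y}\to\|t\|_r$ in probability.

The kernels of propagation at most $m$ form a finite-dimensional space normed by $\|\cdot\|_r$. Choose a finite $\frac14$-net in its unit sphere. With probability tending to one, $\|\cdot\|_{Y'/Y}\le3/2$ on the net. Its maximum $C$ on the sphere then satisfies $C\le3/2+C/4$, which gives (L2).

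In the same way, the norm in (L4) converges in probability to the norm of $\sum_{s\in S}s$ on $\ell^2(Z\times W)$. The Schreier graph of $Z\times W$ is a union of $4$-regular trees, so the limit is $2\sqrt3<7/2$.
\end{proof}

\begin{lem}\label{lem:small}
Condition \textup{(L3)} holds with probability tending to one.
\end{lem}

\begin{proof}
Fix $k$, and suppose that $U$ is a minimal set violating (L3). Let $n_y$ be the number of its points over $y$, and put $w(x):=\log(N/n_{\bar x})$ for $x\in U$. By minimality, each $V\subseteq U$ meets at least $(1+1/k)|V|$ of the edges spanned by $U$. Apply this to $V=\{w>a\}$ and integrate over $a\ge0$. We get
\begin{equation}\label{eq:weights}
\sum_{\text{edges }xx'\text{ in }U}\max\{w(x),w(x')\}\ge\Big(1+\frac1k\Big)\sum_{x\in U}w(x).
\end{equation}

Now fix the numbers $n_y$. Direct each edge of $Y$ towards an endpoint with the smaller value of $n_y$, and direct its lifts accordingly. There are at most
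\[
\prod_y\binom N{n_y}\le\exp\Big(|U|+\sum_{x\in U}w(x)\Big)
\]
choices for $U$. For each $x\in U$, record which of the edges leaving $x$ end in $U$. There are at most $16^{|U|}$ possible records, and a record determines the left side of \eqref{eq:weights}.

A uniform permutation maps a given set of $l$ points into a given set of $n$ points with probability at most $(n/N)^l$. By independence, a record satisfying \eqref{eq:weights} occurs with probability at most $\exp(-(1+1/k)\sum_{x\in U}w(x))$. Summing over all non-zero families $(n_y)$, we bound the probability of a violation by
\[
\Big(1+\sum_{1\le n\le100^{-k}N}\big(16\mathrm e\,(n/N)^{1/k}\big)^n\Big)^{|Y|}-1.
\]
The $n$th summand is at most $2^{-n}$ and tends to zero as $N\to\infty$. Dominated convergence finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
By the two lemmas, it suffices to show that the probability of (L1) has a positive limit. Let $l:=\girth(Y)$, and let $c$ be the number of cycles of length $l$ in $Y$. Let $\Theta$ count the cycles in $Y'$ which map isomorphically onto one of them. Then (L1) holds when $\Theta=0$.

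There are $cN^l$ potential cycles of this kind. For fixed $j$, the number of vertex-disjoint ordered $j$-tuples of them is $(1+o(1))(cN^l)^j$, and each is present with probability $(1+o(1))N^{-jl}$. The union of any other $j$-tuple of distinct cycles has more edges than vertices, so the expected number of such tuples present is $O(1/N)$. The $j$th factorial moment of $\Theta$ therefore tends to $c^j$. Hence $\Theta$ is asymptotically Poisson, and $\PP(\Theta=0)\to\mathrm e^{-c}>0$.
\end{proof}

\begin{defn}\label{defn:admissible}
An \emph{admissible tower} is a sequence of finite transitive $\Gamma$-sets $(X_m)_{m\ge0}$, where $X_0$ is a point, together with lifts $X_{m+1}\to X_m$ of degrees $N_m\ge2$ satisfying (L1)--(L3) with parameter $m$.
\end{defn}

Admissible towers exist by Proposition~\ref{prop:lift}. Indeed, (L4) shows that $\HH(Y'/Y)$ has no non-zero invariant vector, so $Y'$ is transitive whenever $Y$ is. The inverse limit $X$ of an admissible tower is a Cantor space. The action on $X$ is free since $\girth(X_m)>m$, and $\mu$ is ergodic since every level is transitive.

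\section{Sparse sets and Property A}\label{sec:sparse}

Fix an admissible tower. In view of Theorem~\ref{thm:FLZ}, our aim is the following estimate. Its point is that the bound on the mean degree does not depend on $R$.

\begin{prop}\label{prop:degree}
For all integers $R,\Delta\ge1$ there is $\delta>0$ with the following property. Let $A\subseteq X_M$ satisfy $0<|A|\le\delta|X_M|$. Let $G$ be an $R$-graph on $A$ with maximum degree at most $\Delta$ and $\girth(G)>4k$, where $k$ is given by \eqref{eq:kappa}. Then $G$ has mean degree at most $16\sqrt\Delta+12$.
\end{prop}

With $\kappa,k$ as in \eqref{eq:kappa}, we take
\[
L:=100^k\kappa,\qquad n:=8\kappa\Delta,\qquad\Lambda:=L^{n+1},\qquad
\delta:=\frac{\exp(-8\Lambda\kappa)}{\Delta|X_k|}.
\]
Let $A$ and $G$ be as in the proposition. Since $\delta<1/|X_k|$, we have $M>k$. For each ordered pair $(x,y)$ of adjacent vertices of $G$, choose $\gamma_{xy}\in B_R$ with $\gamma_{xy}x=y$ and $\gamma_{yx}=\gamma_{xy}^{-1}$.

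\subsection{Conditional distributions}

Write $x_m$ for the image of $x\in X_M$ in $X_m$, and put $A_v:=\{x\in A:x_m=v\}$ for $v\in X_m$. If $m<M$ and $A_v\neq\emptyset$, define a unit vector $u_v\in\ell^2(X_{m+1})$, supported on the fibre over $v$, by
\[
u_v(z):=\sqrt{|A_z|/|A_v|}\quad\text{for $z$ over $v$.}
\]
Let $g_v$ be its orthogonal projection to $\HH(X_{m+1}/X_m)$. For $x\in A$, set
\[
\Xi(x):=\bigoplus_{m=k}^{M-1}g_{x_m}
\quad\text{and}\quad
r_m(x):=\frac{N_m|A_{x_{m+1}}|}{|A_{x_m}|}\quad(k\le m<M).
\]
Thus $r_m(x)$ is the factor by which the density of $A$ around $x$ changes from level $m$ to level $m+1$.

We first compare these data at nearby points. Part (1) uses Hellinger affinities, in the spirit of Kakutani \cite{Kak}.

\begin{lem}\label{lem:neighbours}
Let $\gamma\in\Gamma$ and $A^\gamma:=A\cap\gamma^{-1}A$. Then:
\begin{enumerate}
\item $\sum_{x\in A^\gamma}\|\gamma\Xi(x)-\Xi(\gamma x)\|^2\le2|A|$;
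\item at most $|A|/\kappa$ points $x\in A^\gamma$ satisfy $|A_{\gamma x_m}|<|A_{x_m}|/\kappa$ for some $m\le M$.
\end{enumerate}
\end{lem}

\begin{proof}
(1). Put $h_m:=\sum_{v\in X_m}\sqrt{|A_v||A_{\gamma v}|}$, so that $h_0=|A|$. Summing over those $v\in X_m$ for which $A_v$ and $A_{\gamma v}$ are non-empty, we have
\begin{align*}
h_m-h_{m+1}&=\sum_v\sqrt{|A_v||A_{\gamma v}|}\,\big(1-\langle\gamma u_v,u_{\gamma v}\rangle\big)\\
&\ge\frac12\sum_v|A_v\cap A^\gamma|\,\|\gamma u_v-u_{\gamma v}\|^2.
\end{align*}
Here we used $|A_v\cap A^\gamma|\le\min\{|A_v|,|A_{\gamma v}|\}$. The projection to $\HH(X_{m+1}/X_m)$ commutes with $\gamma$, so $\|\gamma g_v-g_{\gamma v}\|\le\|\gamma u_v-u_{\gamma v}\|$. Now sum over $m$.

(2). Mark $v\in X_m$ if $|A_{\gamma v}|<|A_v|/\kappa$ and none of its images at earlier levels satisfies this inequality. The sets $A_v$ with $v$ marked are pairwise disjoint, and they cover the points in question. Each contains at most $|A_{\gamma v}|<|A_v|/\kappa$ points of $A^\gamma$.
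\end{proof}

Put $A':=\{x\in A:\|\Xi(x)\|^2\le\kappa\}$. The next lemma shows that, with few exceptions, the density around a point of $A'$ makes a very large jump.

\begin{lem}\label{lem:jumps}
There are $j\in\{1,\dots,n\}$ and $A''\subseteq A'$ with $|A'\setminus A''|\le2|A|/\Delta$ such that, for every $x\in A''$, some $r_m(x)$ exceeds $L^{j+1}$ and no $r_m(x)$ lies in $(L^j,L^{j+1}]$.
\end{lem}

\begin{proof}
Choose $x\in A$ uniformly at random. Fix $v\in X_m$ with $A_v\ne\emptyset$. On the fibre over $v$, consider the function $r:=N_mu_v^2$, and write $\operatorname{av}$ for the uniform average. Then $\operatorname{av}(r)=1$, and for every function $\phi$ we have
\[
\EE[\phi(r_m(x))\mid x_m=v]=\operatorname{av}(r\phi(r)).
\]
With $\beta:=\operatorname{av}(\sqrt r)\in[0,1]$, we also have
\begin{equation}\label{eq:hellinger}
\operatorname{av}\big((\sqrt r-1)^2\big)=2(1-\beta)\le2(1-\beta^2)=2\|g_v\|^2.
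\end{equation}

Since $r\mathbf 1_{r>4}\le4(\sqrt r-1)^2$, it follows that $\PP(r_m(x)>4\mid x_m=v)\le8\|g_v\|^2$. Let $\chi_m$ be the indicator of the event $\sum_{i=k}^m\|g_{x_i}\|^2\le\kappa$. It depends only on $x_m$, and it equals one on $A'$. Hence
\[
\sum_{m=k}^{M-1}\PP\big(x\in A',\ r_m(x)>4\big)\le8\,\EE\sum_{m=k}^{M-1}\chi_m\|g_{x_m}\|^2\le8\kappa.
\]
The intervals $(L^j,L^{j+1}]$ for $1\le j\le n$ are disjoint subsets of $(4,\infty)$. So we can fix $j$ such that at most $8\kappa|A|/n=|A|/\Delta$ points of $A'$ have some $r_m(x)$ in the $j$th interval.

Next, for all $r\ge0$ we have
\[
r^2\mathbf 1_{r\le\Lambda}\le2r-1+4\Lambda(\sqrt r-1)^2.
\]
This is clear for $r>\Lambda$, and otherwise it follows from $(r-1)^2=(\sqrt r+1)^2(\sqrt r-1)^2$. Together with \eqref{eq:hellinger}, it gives
\[
\EE\big[r_m(x)\mathbf 1_{r_m(x)\le\Lambda}\mid x_m=v\big]\le1+8\Lambda\|g_v\|^2\le\exp(8\Lambda\|g_v\|^2).
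\]
Conditioning successively on $x_{M-1},\dots,x_k$, we obtain
\[
\EE\Big[\exp(-8\Lambda\|\Xi(x)\|^2)\prod_{m=k}^{M-1}r_m(x)\mathbf 1_{r_m(x)\le\Lambda}\Big]\le1.
\]
On the other hand,
\[
\prod_{m=k}^{M-1}r_m(x)=\frac{|X_M|}{|X_k||A_{x_k}|}\ge\frac1{\delta|X_k|}=\Delta\exp(8\Lambda\kappa).
\]
Thus at most $|A|/\Delta$ points of $A'$ satisfy $r_m(x)\le\Lambda$ for all $m$. Since $\Lambda\ge L^{j+1}$, removing the two exceptional sets from $A'$ gives $A''$.
\end{proof}

\subsection{Two edge counts}

Outside $A'$, we compare the degrees of $G$ with the norm of its adjacency operator in a free $\Gamma$-set.

\begin{lem}\label{lem:gradual}
At most $(8\sqrt\Delta+1)|A|$ edges of $G$ have an endpoint outside $A'$.
\end{lem}

\begin{proof}
Put $a(x):=1/\max\{\|\Xi(x)\|,\sqrt\kappa\}$ and $\xi(x):=a(x)\Xi(x)$. Then $\|\xi(x)\|\le1$, with equality outside $A'$. The vector $\xi(x)$ is the nearest point of the unit ball to $\Xi(x)/\sqrt\kappa$, and the nearest point map is $1$-Lipschitz. Summing Lemma~\ref{lem:neighbours}(1) over $\gamma\in B_R$ therefore gives
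\begin{equation}\label{eq:flat}
\sum_{(x,y)}\|\gamma_{xy}\xi(x)-\xi(y)\|^2\le2|A|.
\end{equation}
Here and below, $(x,y)$ runs over ordered pairs of adjacent vertices of $G$. We claim that
\begin{equation}\label{eq:tempered}
\sum_{(x,y)}\langle\gamma_{xy}\xi(x),\xi(y)\rangle\le8\sqrt\Delta\,|A|.
\end{equation}

Let $\widetilde G$ be the graph on $\Gamma\times A$ in which $(h,x)$ is adjacent to $(\gamma_{xy}h,y)$ for each neighbour $y$ of $x$. It covers $G$, so its degrees are at most $\Delta$ and its girth exceeds $4k$. It is an $R$-graph in the free $\Gamma$-set $\Gamma\times X_M$. By Corollary~\ref{cor:regular}, its adjacency operator $T$ has norm at most $4\sqrt\Delta$.

Fix $k\le m<M$, and put $w(v):=(\sum_{x\in A_v}a(x)^2)^{1/2}$ for $v\in X_m$. Define a kernel on $X_m$ by
\[
t(\gamma,v):=\sum_{(x,y):\ x_m=v,\ \gamma_{xy}=\gamma}\frac{a(x)a(y)}{w(x_m)w(y_m)}.
\]
Its propagation is at most $R\le k\le m$. The formula
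\[
(Jf)(h,x):=\frac{a(x)}{w(x_m)}f(h,x_m)
\]
defines a contraction $J:\ell^2(\Gamma\times X_m)\to\ell^2(\Gamma\times A)$, and $t^{\Gamma\times X_m}=J^*TJ$. Hence $\|t\|_r\le4\sqrt\Delta$.

Now apply (L2) to the vector $f:=\sum_vw(v)g_v\in\HH(X_{m+1}/X_m)$, where the sum is over $v$ with $A_v\ne\emptyset$. Each $g_v$ is supported on the fibre over $v$, so
\begin{align*}
\sum_{(x,y)}a(x)a(y)\langle\gamma_{xy}g_{x_m},g_{y_m}\rangle
&=\langle t^{X_{m+1}}f,f\rangle\\
&\le8\sqrt\Delta\,\|f\|^2
=8\sqrt\Delta\sum_{x\in A}a(x)^2\|g_{x_m}\|^2.
\end{align*}
Summing over $m$ proves \eqref{eq:tempered}.

All these vectors are real. By \eqref{eq:flat} and \eqref{eq:tempered},
\begin{align*}
\sum_{x\in A\setminus A'}\deg_G(x)
&\le\frac12\sum_{(x,y)}\big(\|\xi(x)\|^2+\|\xi(y)\|^2\big)\\
&=\sum_{(x,y)}\Big(\langle\gamma_{xy}\xi(x),\xi(y)\rangle+\frac12\|\gamma_{xy}\xi(x)-\xi(y)\|^2\Big)\\
&\le(8\sqrt\Delta+1)|A|.\qedhere
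\end{align*}
\end{proof}

Inside $A''$, we sort the vertices by the level of their first large jump.

\begin{lem}\label{lem:abrupt}
At most $3|A|$ edges of $G$ have both endpoints in $A''$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:neighbours}(2), applied to all $\gamma\in B_R$, we may discard at most $|A|$ edges so that every remaining edge $\{x,y\}$ satisfies
\[
\kappa^{-1}\le|A_{y_m}|/|A_{x_m}|\le\kappa\quad\text{for all }m\le M.
\]
For such an edge, $r_m(y)\ge r_m(x)/\kappa^2\ge r_m(x)/L$. If $x,y\in A''$ and $r_m(x)>L^{j+1}$, then $r_m(y)>L^j$, and hence $r_m(y)>L^{j+1}$ by Lemma~\ref{lem:jumps}.

Let $V_m$ be the set of $x\in A''$ for which $m\ge k$ is the first index with $r_m(x)>L^{j+1}$. These sets partition $A''$, and every remaining edge in $A''$ lies within one of them. It suffices to show that each $V_m$ satisfies the hypothesis of Lemma~\ref{lem:forest}.

The image of $V_m$ in $X_{m+1}$ is contained in
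\[
D:=\{z\in X_{m+1}:N_m|A_z|>L|A_{\bar z}|\},
\]
where $\bar z$ is the image of $z$ in $X_m$. This set has at most $N_m/L$ points in each fibre. So $B_RD$ has at most $\kappa N_m/L=100^{-k}N_m$ points in each fibre, and (L3) applies to all its subsets. Given $U\subseteq B_RV_m$, let $c(z)$ be the number of its points over $z\in X_{m+1}$. Then $c$ is supported in $B_RD$, and
\[
e(U)\le\sum_{z,i}\min\{c(z),c(s_iz)\}=\sum_{l\ge1}e(\{c\ge l\})\le\Big(1+\frac1k\Big)|U|.
\]
Thus $V_m$ spans at most $2|V_m|$ edges of $G$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:degree}]
At most $\Delta|A'\setminus A''|\le2|A|$ edges meet $A'\setminus A''$. Adding the bounds of Lemmas~\ref{lem:gradual} and~\ref{lem:abrupt}, we find that $G$ has at most $(8\sqrt\Delta+6)|A|$ edges.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:propertyA}}

The space $\bigsqcup_jA_j$ has bounded geometry. Suppose that it fails Property~A. Apply Theorem~\ref{thm:FLZ} with $b=800$ to obtain graphs $G_n$ and a constant $R$, which we take to be a positive integer. Let $\delta$ be given by Proposition~\ref{prop:degree} for $R$ and $\Delta=1600$. Choose $j_0\ge R$ such that $|A_j|\le\delta|X_{M_j}|$ for all $j>j_0$.

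The vertex sets of the $G_n$ are pairwise disjoint. So for large $n$, the graph $G_n$ avoids $A_1\cup\dots\cup A_{j_0}$ and has girth greater than $4k$. None of its edges joins two different sets $A_j$. Hence its part in some $A_j$ with $j>j_0$ has mean degree greater than $798$. But Proposition~\ref{prop:degree} bounds this mean degree by $16\cdot40+12=652$, a contradiction.\qed

\section{Hyperfiniteness on null sets}\label{sec:null}

Let $X$ be the inverse limit of an admissible tower. We transfer Property~A to its null sets in the following form.

\begin{defn}
An \emph{$\varepsilon$-orientation} of a subset $D$ of a $\Gamma$-set is a function $p:D\times S\to[0,1]$ such that $\sum_{s\in S}p(x,s)\le1$ for all $x\in D$, and
\[
p(x,s)+p(sx,s^{-1})\ge1-\varepsilon\quad\text{whenever }x,sx\in D.
\]
\end{defn}

\subsection{Fractional orientations}

\begin{prop}\label{prop:glue}
Every invariant Borel null set $Z\subseteq X$ has a Borel $\varepsilon$-orientation for every $\varepsilon>0$.
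\end{prop}

We begin with clopen sets.

\begin{lem}\label{lem:clopen}
For every $\varepsilon>0$ there is $\eta>0$ such that each clopen $D\subseteq X$ with $\mu(D)\le\eta$ has a continuous $\varepsilon$-orientation.
\end{lem}

\begin{proof}
A clopen set is the preimage of a subset of some $X_M$, and $\varepsilon$-orientations pull back. So if the lemma fails, there are non-empty sets $A_j\subseteq X_{M_j}$ of density tending to zero which have no $\varepsilon$-orientation. Necessarily $M_j\to\infty$. By Theorem~\ref{thm:propertyA}, there are an integer $\rho$ and probability measures $\xi_x$ on $\bigsqcup_jA_j$, supported within distance $\rho$ of $x$, with $\|\xi_x-\xi_y\|_1<\varepsilon$ whenever $d(x,y)\le1$.

Take $j>\rho$ with $\girth(X_{M_j})>2\rho+2$. For $x\in A_j$, the measure $\xi_x$ is supported in $B_\rho x$, and the map $\gamma\mapsto\gamma x$ is injective on $B_{\rho+1}$. Put
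\[
H(x,s):=\{\gamma x:\gamma\in B_{\rho+1}\text{ has rightmost letter }s\}
\quad\text{and}\quad p(x,s):=\xi_x(H(x,s)).
\]
The four sets $H(x,s)$ are disjoint. Suppose that $y=sx\in A_j$. The reduced form of $\gamma s$ ends in $s$ exactly when $\gamma$ does not end in $s^{-1}$. Hence $\xi_y(H(x,s))=1-p(y,s^{-1})$, and so $p(x,s)+p(y,s^{-1})\ge1-\varepsilon$. This contradicts the choice of $A_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
Let $\eta$ be as in Lemma~\ref{lem:clopen}. Choose integers $\rho_j\ge2^j/\varepsilon$ for $j\ge1$, and put $\eta_j:=\eta/|B_{\rho_j}|$. The set $Z$ lies in an open set of measure at most $\eta_1$, which is a disjoint union of a sequence of clopen sets. Group this sequence into consecutive finite blocks, so that the terms after the $j$th block have total measure at most $\eta_{j+1}$. This gives clopen sets $D_j$ with
\[
Z\subseteq\bigcup_jD_j\quad\text{and}\quad\mu(D_j)\le\eta_j.
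\]
Let $p_j$ be a continuous $\varepsilon$-orientation of $B_{\rho_j}D_j$, extended by zero to $X\times S$. Using the Schreier metric of $X$, define Borel functions
\[
\psi_j(x):=\max\{0,1-d(x,D_j)/\rho_j\}\quad\text{and}\quad\theta_j:=\psi_j\prod_{i<j}(1-\psi_i).
\]
For $x\in Z$, some $\psi_j(x)$ equals one. So $(\theta_j(x))_j$ is a probability vector, namely the law of the first success in independent trials with success probabilities $\psi_j(x)$. Coupling the trials for $x$ and $sx$, where $s\in S$, gives
\[
\sum_j|\theta_j(x)-\theta_j(sx)|\le2\sum_j|\psi_j(x)-\psi_j(sx)|\le2\sum_j\rho_j^{-1}\le2\varepsilon.
\]

Put $p(x,s):=\sum_j\theta_j(x)p_j(x,s)$ for $x\in Z$. Clearly $\sum_sp(x,s)\le1$. If $\theta_j(x)>0$, then both $x$ and $sx$ lie in $B_{\rho_j}D_j$. Therefore
\[
p(x,s)+p(sx,s^{-1})\ge\sum_j\theta_j(x)\big(p_j(x,s)+p_j(sx,s^{-1})\big)-2\varepsilon\ge1-3\varepsilon.
\]
As $\varepsilon$ was arbitrary, this proves the proposition.
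\end{proof}

\subsection{From orientations to hyperfiniteness}

We use two known results on Borel graphs of bounded degree. First, such a graph has a proper Borel colouring with finitely many colours, and hence a Borel maximal independent set \cite[Section~4]{KST}. Second, finite Borel asymptotic dimension implies hyperfiniteness:

\begin{thm}[{\cite[Theorem~7.1]{CJMST}}]\label{thm:asdim}
Consider a Borel graph of bounded degree with its path metric. Suppose that there is $C$ such that, for every $r$, some Borel equivalence relation has classes of uniformly bounded diameter and at most $C$ classes meeting each ball of radius $r$. Then the connectedness relation of the graph is hyperfinite.
\end{thm}

The next argument is adapted from \cite{NV}.

\begin{prop}\label{prop:hyperfinite}
Let $Z$ be a standard Borel space with a free Borel action of $\Gamma$. If $Z$ has a Borel $\varepsilon$-orientation for every $\varepsilon>0$, then $E_Z$ is hyperfinite.
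\end{prop}

\begin{proof}
We check the hypothesis of Theorem~\ref{thm:asdim} with $C=4$ for the Schreier graph, which is a forest. Fix an integer $r\ge1$ and a Borel $\varepsilon$-orientation $p$ with $\varepsilon=1/(50r)$. Write $p(x,y)$ for $p(x,s)$ when $y=sx$. After scaling down the two values on each edge, we may assume that $p(x,y)+p(y,x)=1-\varepsilon$.

Direct an edge from $x$ to $y$ if $p(x,y)>1/2$. Each $x$ has at most one outgoing edge. Let $f(x)$ be its other end, and put $f(x):=x$ if there is none. Call the undirected edges \emph{balanced}; both values of $p$ on such an edge lie in $[1/2-\varepsilon,1/2]$. Let $Z_1$ be the set of points within distance $2r$ of an endpoint of a balanced edge, and put $Z_2:=Z\setminus Z_1$. We partition these two sets separately.

\smallskip
\emph{The set $Z_1$.} Let $\mathcal L$ be the graph on $Z$ formed by the edges on which both values of $p$ exceed $1/3$. Its degrees are at most two. Along any geodesic $x_0,\dots,x_l$ we have
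\[
p(x_i,x_{i+1})\le1-p(x_i,x_{i-1})=p(x_{i-1},x_i)+\varepsilon.
\]
Suppose that $l\le8r$ and that the first and last edges are balanced. Applying this inequality in both directions, we see that all values of $p$ on the geodesic are at least $1/2-l\varepsilon>1/3$. So the geodesic lies in $\mathcal L$.

For $x\in Z_1$, choose in a Borel way an endpoint $c(x)$ of a balanced edge with $d(x,c(x))\le2r$. If $x,x'\in Z_1$ lie in a ball $B$ of radius $r$, then $d(c(x),c(x'))\le6r$, and the corresponding balanced edges span a geodesic of length at most $6r+2\le8r$. Hence $c(B\cap Z_1)$ lies on a path in $\mathcal L$ of length at most $6r$.

Choose a Borel set $Q$ of edges of $\mathcal L$ which is maximal subject to no path in $\mathcal L$ of length at most $6r$ containing two of them. By maximality, the components of $\mathcal L\setminus Q$ have at most $12r$ edges. Declare $x,x'\in Z_1$ equivalent if $c(x)$ and $c(x')$ lie in the same component of $\mathcal L\setminus Q$. The classes have diameter at most $16r$, and each ball of radius $r$ meets at most two of them.

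\smallskip
\emph{The set $Z_2$.} Draw an arc from each $x\in Z$ to every point of $\{f(x),\dots,f^{2r}(x)\}\setminus\{x\}$. We need a Borel set $I$ containing no arc, which can be reached from every point along at most two arcs. We use the construction of Chv\'atal and Lov\'asz \cite{CL}. Take a finite proper Borel colouring of the graph of arcs. Going through the colours in increasing order, put $x$ into $I_1$ unless it has an arc to a point already in $I_1$. All arcs within $I_1$ then increase the colour. Going through the colours in decreasing order, put $x\in I_1$ into $I$ unless it has an arc to a point already in $I$. This set $I$ is as required.

Let $h(x)$ be the first point of $I$ in the sequence $f^r(x),f^{r+1}(x),\dots$. Then $d(x,h(x))\le5r$. Declare $x,x'\in Z_2$ equivalent if $h(x)=h(x')$. The classes have diameter at most $10r$.

Suppose that the ball $B$ of radius $r$ about $z$ meets $Z_2$. Then all edges in $B$ are directed. No vertex has two outgoing edges, so each $y\in B$ satisfies $f^a(y)=f^b(z)$ for some $a,b\ge0$ with $a+b\le r$. Thus $f^r(y)\in\{z,f(z),\dots,f^{2r}(z)\}$. This set contains at most one point of $I$, so $h$ takes at most two values on $B$.

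\smallskip
Together, the two partitions have at most four classes meeting any ball of radius $r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:null}}

We recall three standard facts; see \cite{DJK} and \cite[Section~1]{JKL}. A countable Borel equivalence relation is hyperfinite if and only if it is Borel reducible to $E_0$. Its restrictions to a Borel set and to the saturation of that set are bireducible. Finally, the orbit relation of a free probability measure preserving action of a non-amenable countable group is not hyperfinite.

We may therefore assume that $Z$ is invariant. If $\mu(Z)=0$, then $E_X|Z$ is hyperfinite by Propositions~\ref{prop:glue} and~\ref{prop:hyperfinite}. If $\mu(Z)>0$, then $\Gamma$ acts freely on $Z$ and preserves a probability measure, so $E_X|Z$ is not hyperfinite.\qed

\section{Successors of $E_0$}\label{sec:succ}

We use the Lusin--Novikov and Jankov--von Neumann uniformisation theorems \cite[18.10 and 18.1]{Kec}. By the former, a Borel reduction between countable relations has Borel range, and its domain relation is bireducible with the restriction of the target to that range.

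\subsection{Minimality}

Every non-smooth countable Borel equivalence relation $F$ satisfies
\begin{equation}\label{eq:absorb}
F\oplus E_0\le_BF.
\end{equation}
Indeed, there is a Borel reduction of $E_0$ to $F$ by \cite{HKL}. The saturation $C$ of its range is Borel, and $F|C\sim_BE_0\sim_BE_0\oplus E_0$. So we can reduce $F|C\oplus E_0$ to $F|C$ and use the identity outside $C$.

\begin{prop}\label{prop:minimal}
Let $X$ be the inverse limit of an admissible tower. Then $E_0<_BE_X$. Let $\varphi$ be a Borel reduction of a Borel equivalence relation $F$ to $E_X$. Then either the saturation of the range of $\varphi$ is null and $F\le_BE_0$, or it is conull and $F\sim_BE_X$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:null}, $E_X$ is not hyperfinite, so $E_0<_BE_X$ by \cite{HKL}. The saturation of the range of $\varphi$ is analytic and invariant. It is therefore measurable, and it is null or conull by ergodicity.

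In the first case it lies in a Borel null set $Z$, and $F\le_BE_X|Z\le_BE_0$ by Theorem~\ref{thm:null}.

In the second case, the Jankov--von Neumann theorem gives a measurable map $\psi$, defined almost everywhere, with $\varphi(\psi(x))\,E_X\,x$. It is Borel on some invariant conull Borel set $B$, and there it reduces $E_X|B$ to $F$. By Theorem~\ref{thm:null}, the relation $E_X|(X\setminus B)$ is hyperfinite and $E_X|B$ is not smooth. Using \eqref{eq:absorb}, we conclude that
\[
E_X\le_BE_X|B\oplus E_0\le_BE_X|B\le_BF.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:successor}}

It remains to produce continuum many incomparable examples. We use a separability argument of the kind found in \cite{Hj05,GP}.

List the finite binary words in order of increasing length, and let $X_\emptyset$ be a point. For a word $\sigma$ of length $m+1$ with parent $\sigma^-$, obtain $X_\sigma\to X_{\sigma^-}$ from Proposition~\ref{prop:lift} with parameter $m$. Take $W$ to be the disjoint union of all the sets constructed earlier. Each $\alpha\in\{0,1\}^\NN$ then determines an admissible tower $(X^\alpha_m)$, with limit $(X^\alpha,\mu^\alpha)$ and orbit relation $E^\alpha$.

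Put $\HH_\emptyset:=\CC$ and $\HH_\sigma:=\HH(X_\sigma/X_{\sigma^-})$. The representation of $\Gamma$ on $L^2(X^\alpha\times X^\beta)$ is the direct sum of the spaces $\HH_\sigma\otimes\HH_\tau$, where $\sigma$ and $\tau$ are initial segments of $\alpha$ and $\beta$. When $\sigma\ne\tau$, condition (L4) for the later of the two words bounds the norm of $\sum_{s\in S}s$ on this summand by $7/2$. If $\alpha\ne\beta$, only finitely many summands remain, and they are finite-dimensional. Hence
\begin{equation}\label{eq:gap}
\limsup_m\Big|\sum_{s\in S}\langle s\zeta_m,\zeta_m\rangle\Big|\le\frac72
\end{equation}
whenever $\alpha\ne\beta$ and $(\zeta_m)$ tends weakly to zero in the unit ball of $L^2(X^\alpha\times X^\beta)$.

\begin{lem}\label{lem:countable}
Let $X$ be the inverse limit of an admissible tower. Then $E^\alpha\le_BE_X$ for only countably many $\alpha$.
\end{lem}

\begin{proof}
Let $\widehat E$ be the relation on $X\times\NN$ which relates $(x,i)$ and $(y,j)$ when $x\,E_X\,y$. It preserves the product $\widehat\mu$ of $\mu$ and counting measure. Equip $\widehat E$ with the $\sigma$-finite measure
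\[
\omega(C):=\int|\{z':(z,z')\in C\}|\,d\widehat\mu(z).
\]

Suppose that $\varphi_\alpha$ reduces $E^\alpha$ to $E_X$. By the Lusin--Novikov theorem, it is the first coordinate of a Borel injection $\iota_\alpha:X^\alpha\to X\times\NN$. The formula $Z\mapsto\widehat\mu(\iota_\alpha Z)$ defines a $\sigma$-finite invariant measure on $X^\alpha$. For Borel $Z$, the relation $E^\alpha|Z$ is hyperfinite exactly when $E_X|\varphi_\alpha(Z)$ is. By Theorem~\ref{thm:null}, applied on both sides, this measure has the same null sets as $\mu^\alpha$. By ergodicity, it equals $c_\alpha\mu^\alpha$ for some $0<c_\alpha<\infty$. In particular, for $s\in S$ the set
\[
C_{\alpha,s}:=\{(\iota_\alpha(x),\iota_\alpha(sx)):x\in X^\alpha\}\subseteq\widehat E
\]
has $\omega$-measure $c_\alpha$.

Assume that there are uncountably many such $\alpha$. Then $c_\alpha$ is bounded away from zero on an uncountable set of them. Since $L^1(\widehat E,\omega)$ is separable, we can find $\alpha\ne\beta$ with
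\[
\omega(C_{\alpha,s}\setminus C_{\beta,s})<c_\alpha/100\quad\text{for all }s\in S.
\]
Let $\theta:=\iota_\beta^{-1}\iota_\alpha$, with its natural Borel domain $D\subseteq X^\alpha$. For each $s\in S$, the set of $x$ with $x,sx\in D$ and $\theta(sx)=s\theta(x)$ has measure greater than $0.99$.

Define $\zeta_m(x,y):=|X_m^\beta|^{1/2}$ if $x\in D$ and the points $y$ and $\theta(x)$ have the same image in $X^\beta_m$. Put $\zeta_m(x,y):=0$ otherwise. Then $\|\zeta_m\|_2\le1$ and $\|\zeta_m\|_1\le|X^\beta_m|^{-1/2}\to0$, so $\zeta_m\to0$ weakly. But $\langle s\zeta_m,\zeta_m\rangle\ge0.99$ for each of the four elements $s\in S$. This contradicts \eqref{eq:gap}.
\end{proof}

By Lemma~\ref{lem:countable}, the relations $E^\alpha$ fall into continuum many $\sim_B$-classes. By Proposition~\ref{prop:minimal}, each satisfies the dichotomy of Theorem~\ref{thm:successor}, and any two comparable ones are bireducible. This completes the proof of Theorem~\ref{thm:successor}.\qed

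\subsection{Applications to the reducibility order}

\begin{proof}[Proof of Corollary~\ref{cor:covers}]
(1). By Theorem~\ref{thm:null}, $E_X$ is not measure reducible to $E_0$. Suppose that $F$ is measure reducible to $E_X$ but not to $E_0$. Then some Borel set $Y$ satisfies $F|Y\le_BE_X$ and $F|Y\not\le_BE_0$. Theorem~\ref{thm:successor} gives $E_X\le_BF|Y\le_BF$.

(2). Clearly $F<_BF\oplus E_X$. Suppose that $F\le_BF'\le_BF\oplus E_X$. Then $F'=F_1'\oplus F_2'$ with $F_1'\le_BF$ and $F_2'\le_BE_X$. If $F_2'\le_BE_0$, then $F'\le_BF$ by \eqref{eq:absorb}.

Otherwise $F_2'\sim_BE_X$, so $F\le_BF_1'\oplus E_X$. Since $E_X\not\le_BF$, the part of $F$ which is sent to $E_X$ reduces to $E_0$. Using \eqref{eq:absorb} for $E_X$, we obtain
\[
F\oplus E_X\le_BF_1'\oplus E_0\oplus E_X\le_BF_1'\oplus E_X\le_BF'.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:segment}]
Choose pairwise incomparable relations $F_i$, $i\in\NN$, among the $E^\alpha$. For a sequence $\mathbf n=(n_i)$ with values in $\{0,1,2,\dots,\infty\}$, let $F(\mathbf n)$ be the disjoint union of $E_0$ and of $n_i$ copies of $F_i$ for each $i$. Clearly $\mathbf n\le\mathbf n'$ implies $F(\mathbf n)\le_BF(\mathbf n')$.

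Conversely, take a Borel reduction of $F(\mathbf n)$ to $F(\mathbf n')$, and consider a copy of $F_i$ in its domain. By ergodicity, an invariant conull subset of this copy is sent into a single summand. The relation on that subset is not hyperfinite, so the summand is a copy of some $F_j$. By Proposition~\ref{prop:minimal}, the relation on the subset is bireducible with both $F_i$ and $F_j$, and the saturation of its image is conull. In particular $j=i$. Different copies have images with disjoint saturations, so they are assigned different summands. Hence $\mathbf n\le\mathbf n'$.

Finally, let $F\le_BF(\mathbf n)$ be non-smooth. Split $F$ according to the summands of $F(\mathbf n)$. By Proposition~\ref{prop:minimal}, each piece either reduces to $E_0$ or is bireducible with the corresponding $F_i$. The union of the pieces of the first kind reduces to $E_0$. If there are no other pieces, then $F\sim_BE_0$ by \cite{HKL}. Otherwise \eqref{eq:absorb} shows that $F\sim_BF(\mathbf n')$, where $n_i'$ counts the pieces bireducible with $F_i$. Thus the classes of the $F(\mathbf n)$ form a downward closed set.
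\end{proof}

\end{document}
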